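# ExactlyN by induction on the number of players

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a half-page proof that $k$ players can solve ExactlyN in the number-on-forehead model with $O_k((\log N)^{1/(k-1)})$ bits. For every $k\ge 4$ this implies the theorem of Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman, and improves its exponent $1/\lceil\log k\rceil$. Their theorem for $k=3$ is Green's bound, whose short proof we include.

## 1. Introduction

In the deterministic number-on-forehead model there are $k$ inputs $x_1,\dots,x_k$, and player $i$ sees all of them except $x_i$. The players write bits on a shared board until the board determines the answer. In ExactlyN the inputs lie in $[N]$, and the question is whether they sum to $N$. Logarithms are in base 2, and $k$ is fixed as $N\to\infty$. Put $\lambda=\log(4/3)$.

### Previous results

Chandra, Furst and Lipton [2] introduced the problem and reduced it to constructing progression-free sets. With the sets of Behrend [1] and Rankin [9], this gives cost
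$$\bigl(t\,2^{(t-1)/2}+o(1)\bigr)(\log N)^{1/t},\qquad t=\lceil\log k\rceil .$$
For $k=3$, Linial and Shraibman [8] improved the constant, and Green [3] lowered it to $2\sqrt{2\lambda}=1.822\ldots$. Hunter [5] improved the lower-order term in Green's construction. Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman improved Rankin's constant for all $k$.

**Theorem A** ([4, Theorem 1]). *For fixed $k\ge3$, the $k$-player complexity of ExactlyN is at most*
$$\Bigl(1-\frac{c_k}{t}\Bigr)\,t\,2^{(t-1)/2}(\log N)^{1/t}+o\bigl((\log N)^{1/t}\bigr).$$

Here $c_k=\log\bigl(1+E_{k-1}/(k-1)!\bigr)\in(0,1)$, where $E_m$ is the $m$th Euler zigzag number. Their proof gives the slightly stronger bound
$$t\,2^{(t-1)/2}\bigl((1-c_k)\log N\bigr)^{1/t}+O_k(\log\log N),\tag{1}$$
which implies Theorem A because $(1-c_k)^{1/t}\le 1-c_k/t$.

That proof runs Rankin's induction through polynomial progressions and finite differences. It then saves a constant factor by recovering carries from their parities, covering the inputs by random shifts, and evaluating a probability with Eulerian numbers of types A and B. I know of no simpler proof for general $k$, and of no earlier improvement to the exponent $1/t$.

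### What is new

Let $D_k(n)$ be the number-on-forehead complexity of the following problem:

> Given integers $x_1,\dots,x_k$ with the promise $|x_1+\dots+x_k|<2^n$, decide whether $x_1+\dots+x_k=0$.

The function $D_k$ is nondecreasing. Replacing $x_k$ by $x_k-N$ shows that ExactlyN costs at most $D_k(\lceil\log (kN)\rceil)$.

**Theorem 1.** *For all $k\ge2$ and $n\ge1$,*
$$D_k(n)\le 5^{k-2}\,k!\,\bigl\lceil n^{1/(k-1)}\bigr\rceil .$$

The idea is that a sum of vectors $\delta=v_1+\dots+v_k$ vanishes exactly when it is orthogonal to every $v_i$. All players except player $i$ know $v_i$. For these $k-1$ players, testing $\langle v_i,\delta\rangle=0$ is the original problem again, with much shorter numbers.

For three players we also need the leading constant.

**Theorem 2** (Green [3]). $D_3(n)\le 2\sqrt{2\lambda n}+O(\log n)$.

**Proof of (1), and hence of Theorem A.** If $k\ge4$, then $k\le 2^{k-2}$, so $t<k-1$. Theorem 1 therefore gives cost $o((\log N)^{1/t})$, which is below (1) for large $N$. If $k=3$, then $t=2$ and $E_2=1$, so $1-c_3=\lambda$ and (1) is the bound of Theorem 2. ∎

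Thus Sections 2 and 3 are the whole proof, and they rely on no cited result. For $k\ge4$ only Section 2 is needed. It uses no progressions, polynomials or probability. Its protocol is explicit, and its advantage over Rankin's bound grows with $k$. This answers Open Problem 1 (for $k\ge4$) and Open Problem 3 in the arXiv version of [4].

The use of digit vectors and the Euclidean norm goes back to Behrend [1], and announcing carries comes from [7] and [4]. The new ingredient is the step that removes a player.

Section 4 derives the consequence for corner-free sets. The appendix, which is not needed for Theorem A, improves the three-player constant as well.

## 2. The induction

**Lemma 3.** *For all integers $k\ge3$ and $b,d\ge1$,*
$$D_k(bd)\le d\lceil\log k\rceil+k\,D_{k-1}\bigl(2b+\lceil\log (kd)\rceil\bigr).$$

**Proof.** Put $q=2^b$. For an integer $x$, let $\operatorname{dig}(x)\in\{0,\dots,q-1\}^d$ list the base-$q$ digits of $x\bmod q^d$, least significant first. Define
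$$\delta=\operatorname{dig}(x_1+\dots+x_{k-1})-\operatorname{dig}(-x_k).$$
Then $\delta=0$ if and only if $q^d$ divides $\sum x_i$. By the promise, this holds if and only if $\sum x_i=0$.

*Step 1: announce the carries.* Player $k$ adds the residues of $x_1,\dots,x_{k-1}$ modulo $q^d$ column by column and announces the carries $\kappa_1,\dots,\kappa_d\in\{0,\dots,k-2\}$. This takes at most $d\lceil\log k\rceil$ bits. With $\kappa_0=0$, everyone now knows the vector $\gamma=(\kappa_{j-1}-q\kappa_j)_{j=1}^d$, which satisfies
$$\operatorname{dig}(x_1+\dots+x_{k-1})=\operatorname{dig}(x_1)+\dots+\operatorname{dig}(x_{k-1})+\gamma .$$
Set $v_i=\operatorname{dig}(x_i)$ for $i<k$, and $v_k=\gamma-\operatorname{dig}(-x_k)$. Every player other than $i$ knows $v_i$, and
$$\delta=v_1+\dots+v_k .$$
The entries of $\delta,v_1,\dots,v_{k-1}$ are less than $q$ in absolute value, so those of $v_k$ are less than $kq$. Hence
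$$|\langle v_i,\delta\rangle|<kdq^2\qquad\text{for every } i.\tag{2}$$

*Step 2: let each player sit out in turn.* For each $i$, the players other than $i$ test whether
$$\langle v_i,\delta\rangle=\langle v_i,v_i\rangle+\sum_{j\ne i}\langle v_i,v_j\rangle$$
is zero. They all know $v_i$, so the term $\langle v_i,v_j\rangle$ is known to all of them except possibly player $j$. Treat it as the number on player $j$'s forehead, and add the commonly known term $\langle v_i,v_i\rangle$ to the first of these numbers. This is an instance of our problem with $k-1$ players. By (2), it costs at most $D_{k-1}(2b+\lceil\log(kd)\rceil)$ bits.

The players accept if all $k$ tests return zero. If $\delta=0$, they accept. Conversely, if they accept, then
$$\|\delta\|^2=\sum_{i=1}^k\langle v_i,\delta\rangle=0,$$
so $\delta=0$. ∎

**Proof of Theorem 1.** Put $C_k=5^{k-2}k!$. It suffices to prove, by induction on $k$, that $D_k(d^{k-1})\le C_kd$ for every integer $d\ge1$.

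For $k=2$, player 2 announces $x_1\bmod 2^d$ and player 1 gives the answer. This takes $d+1\le C_2d$ bits.

For $k\ge3$, apply Lemma 3 with $b=d^{k-2}$. Since $\lceil\log(kd)\rceil\le k+d-2\le(k-1)b$, we have
$$2b+\lceil\log(kd)\rceil\le(k+1)b\le(4d)^{k-2}.$$
The induction hypothesis now gives
$$D_k(d^{k-1})\le kd+k\,C_{k-1}\cdot 4d\le 5kC_{k-1}d=C_kd .\qquad ∎$$

## 3. The constant for three players

This section is Green's argument, turned into a protocol by the covering trick of [2] and [8].

**Lemma 4.** *Let $M\ge2^n$, $R\ge1$ and $\rho>0$. Let $B\subset\mathbb Z^d$ consist of vectors of length at most $R$, and let $\varphi:\mathbb Z^d\to\mathbb Z_M$ be a homomorphism that is injective on $B$. If at least $\rho M^2$ triples in $B^3$ have sum zero, then*
$$D_3(n)\le\log(1/\rho)+2\log R+\log\log M+O(1).$$

**Proof.** By the promise, we may regard the inputs as elements of $\mathbb Z_M$. Let $H$ be the group of zero-sum triples in $\mathbb Z_M^3$, so $|H|=M^2$. Let $S\subseteq H$ be the image under $\varphi$ of the zero-sum triples in $B^3$, so $|S|\ge\rho|H|$.

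A given point of $H$ is missed by $\lceil 3\rho^{-1}\ln M\rceil$ independent random translates of $S$ in $H$ with probability at most $M^{-3}$. Hence some family of this many translates covers $H$. Fix one in advance.

Player 3 names a translate $S+h$ in the family that contains $(x_1,x_2,-x_1-x_2)$. Replace each $x_i$ by $x_i-h_i$. The sum is unchanged, and now $(x_1,x_2,-x_1-x_2)\in S$.

Player 1 says whether $x_3\in\varphi(B)$. If not, the sum is nonzero and the players reject. Otherwise let $v_i\in B$ be the preimage of $x_i$, and put $\delta=v_1+v_2+v_3$. If $\sum x_i=0$, then $(x_1,x_2,x_3)\in S$, so $\delta=0$ by injectivity. The converse follows by applying $\varphi$.

Player 3 knows $u=v_1-v_2$, player 1 knows $u-\delta=-2v_2-v_3$, and player 2 knows $u+\delta=2v_1+v_3$. Player 3 announces the integer $\|u\|^2\le4R^2$. The other two say whether their vectors have the same squared length. Since
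$$\|u-\delta\|^2+\|u+\delta\|^2=2\|u\|^2+2\|\delta\|^2,$$
both say yes exactly when $\delta=0$. Adding the message lengths gives the bound. ∎

**Proof of Theorem 2.** Let $d=\lceil\sqrt{2n/\lambda}\,\rceil$, and let $q=2m+1$ be the least odd integer with $q\ge2^{n/d}$. Take
$$M=q^d,\qquad B=\{-m,\dots,m\}^d,\qquad R=q\sqrt d,\qquad \varphi(a_1,\dots,a_d)=\sum_j a_jq^{j-1}.$$
The map $\varphi$ is injective on $B$ by uniqueness of balanced base-$q$ digits. Among the $q^2$ pairs $(a,a')\in\{-m,\dots,m\}^2$, exactly $m(m+1)<q^2/4$ have $|a+a'|>m$. So we may take $\rho=(3/4)^d$, and Lemma 4 gives
$$D_3(n)\le\lambda d+2n/d+O(\log n)=2\sqrt{2\lambda n}+O(\log n).\qquad ∎$$

This completes the proof of Theorem A.

## 4. Corner-free sets

A *corner* in $[N]^r$ is a set $\{a,a+he_1,\dots,a+he_r\}$ with $h\ne0$. The standard argument of [2] gives the following. For $r\ge3$ it improves the exponent $1/\lceil\log(r+1)\rceil$ in [4, Corollary 2].

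**Corollary 5.** *For $r,N\ge2$, the grid $[N]^r$ has a corner-free subset of density at least*
$$2^{-D_{r+1}(\lceil\log N\rceil)}\ \ge\ 2^{-O_r((\log N)^{1/r})}.$$

**Proof.** Fix an optimal protocol, and colour $a\in[N]^r$ by its transcript on the input $(a,-\sum a_i)$. There are at most $2^{D_{r+1}(\lceil\log N\rceil)}$ colours.

Suppose that $a,a+he_1,\dots,a+he_r$ all have colour $\tau$, and consider the input $z=(a,-\sum a_i-h)$. Player $r+1$ cannot distinguish $z$ from the input attached to $a$. Player $i\le r$ cannot distinguish it from the input attached to $a+he_i$. By induction on the bits written, the transcript on $z$ is also $\tau$, so $z$ is accepted. Its sum $-h$ satisfies the promise, so $h=0$.

Thus every colour class is corner-free. Take the largest. ∎

## Appendix. A better constant for three players

Hunter [6] improved the lower bound for the triangle removal lemma by replacing Green's cube with a Euclidean ball. He noted that this did not give a new bound for corners. Combining his idea with a random homomorphism does give one, and lowers the constant from $1.822\ldots$ to $2\sqrt\lambda=1.288\ldots$.

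**Proposition 6.** $D_3(n)\le2\sqrt{\lambda n}+O(\log n)$.

**Proof.** Put $d=\lceil2\sqrt{n/\lambda}\,\rceil$, $r=\sqrt d\,2^{n/d}$ and $R=r+\sqrt d$. Let $K\subset\mathbb R^d$ be the closed ball of radius $r$ about the origin, and let $V$ be its volume. Let $B_0$ be the set of integer vectors of length at most $R$.

The ball $K$ contains $[0,2^{n/d}]^d$. The unit cubes centred at the points of $B_0$ cover $K$ and lie in the ball of radius $r+2\sqrt d$. Hence
$$2^n\le V\le|B_0|\le(1+2^{1-n/d})^d\,V=O(V).$$

*Counting triples.* Let $x\in K$ be nonzero. The convex set $K\cap(K-x)$ contains the $(d-1)$-dimensional ball of radius $\sqrt3\,r/2$ that is centred at $-x/2$ and orthogonal to $x$. It also contains the two points $-x/2\pm rx/(2\|x\|)$, and hence the resulting double cone.

Let $A$ be the volume of a $(d-1)$-dimensional ball of radius $r$, so that $V\le2rA$. The double cone has volume
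$$\frac rd\Bigl(\frac34\Bigr)^{(d-1)/2}A\ \ge\ \frac V{2d}\Bigl(\frac34\Bigr)^{d/2}.$$
So the pairs $(x,y)$ with $x,y,x+y\in K$ have volume at least $T=(3/4)^{d/2}V^2/(2d)$.

Round $x$ and $y$ to nearest integer vectors $u$ and $v$. Then $u,v,-u-v\in B_0$, and each pair $(u,v)$ arises from a set of volume at most 1. Thus $B_0^3$ contains at least $T$ zero-sum triples.

*Choosing $\varphi$.* By Bertrand's postulate there is a prime $M$ with $6|B_0|\le M\le12|B_0|$. Since $M>|B_0|>2\lfloor R\rfloor$, distinct points of $B_0$ remain distinct modulo $M$. Therefore a uniformly random homomorphism $\varphi:\mathbb Z^d\to\mathbb Z_M$ gives any two of them the same image with probability $1/M$.

Let $B$ consist of the points of $B_0$ that share their image with no other point of $B_0$. Each point is lost with probability at most $1/6$, so each triple survives with probability at least $1/2$. Fix $\varphi$ for which at least $T/2$ zero-sum triples survive.

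Lemma 4 applies with $\rho=T/(2M^2)=\Omega((3/4)^{d/2}/d)$. Also $\log M=O(n)$, because $V\le(2r)^d$. We obtain
$$D_3(n)\le\lambda d/2+2n/d+O(\log n)=2\sqrt{\lambda n}+O(\log n).\qquad ∎$$

## References

1. F. A. Behrend, *On sets of integers which contain no three terms in arithmetical progression*, Proc. Natl. Acad. Sci. USA 32 (1946), 331–332.
2. A. K. Chandra, M. L. Furst and R. J. Lipton, *Multi-party protocols*, STOC 1983, 94–99.
3. B. Green, *Lower bounds for corner-free sets*, New Zealand J. Math. 51 (2021), 1–2. arXiv:2102.11702.
4. L. Hambardzumyan, T. Pitassi, S. Sherif, M. Shirley and A. Shraibman, *An improved protocol for ExactlyN with more than 3 players*, ITCS 2024, article 58. arXiv:2309.06554.
5. Z. Hunter, *Corner-free sets via the torus*, arXiv:2209.10012.
6. Z. Hunter, *An improved construction for the triangle removal lemma*, arXiv:2507.05231.
7. N. Linial, T. Pitassi and A. Shraibman, *On the communication complexity of high-dimensional permutations*, ITCS 2019. arXiv:1706.02207.
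8. N. Linial and A. Shraibman, *Larger corner-free sets from better NOF Exactly-N protocols*, Discrete Analysis 2021:19. arXiv:2102.00421.
9. R. A. Rankin, *Sets of integers containing not more than a given number of terms in arithmetical progression*, Proc. Roy. Soc. Edinburgh Sect. A 65 (1961), 332–344.
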